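\documentclass[11pt,oneside]{amsart}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,bm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{introtheorem}{Theorem}
\newtheorem{introcor}[introtheorem]{Corollary}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}

\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}\newcommand{\cK}{\mathcal K}\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}\newcommand{\cR}{\mathcal R}\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}\newcommand{\cZ}{\mathcal Z}
\newcommand{\fC}{\mathfrak C}\newcommand{\fS}{\mathfrak S}\newcommand{\fG}{\mathfrak G}
\newcommand{\mfv}{\mathfrak v}\newcommand{\Nz}{\mathbb N}\newcommand{\bmF}{\bm F}
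\newcommand{\F}{{\rm F}}\newcommand{\Til}{{\rm Til}}\newcommand{\Sub}{{\rm Sub}}
\newcommand{\Aut}{{\rm Aut}}\newcommand{\Lk}{{\rm Lk}}\newcommand{\ev}{{\rm ev}}
\newcommand{\id}{{\rm id}}\newcommand{\rms}{{\rm s}}\newcommand{\sE}{\mathsf E}

\begin{document}

\title[Finiteness properties of topological full groups]{Finiteness properties of topological full groups.\\ Garside categories and rational groupoids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that topological full groups attached to left cancellative small categories with finitely many objects and a locally finite Garside family inherit type $\F_n$ from the groups of units, provided the groupoid has no finite orbit. This strengthens a theorem of Xin Li by removing its structural assumptions, and the condition on orbits cannot be dropped. It covers all finite cofinal higher rank graphs without sources and all finitely generated Artin--Tits monoids. The same method characterizes type $\F_n$ for topological full groups of finite-state groupoids over irreducible shifts of finite type. It also proves Nekrashevych's conjecture that R\"over--Nekrashevych groups of contracting self-similar groups are of type $\F_\infty$.
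\end{abstract}

\maketitle

\section{Introduction}

A group is of type $\F_n$ if it has a classifying space with finite $n$-skeleton, and of type $\F_\infty$ if this holds for all $n$. Brown proved that Thompson's group $V$ is of type $\F_\infty$ \cite{Bro}. Since $V$ is the topological full group of the groupoid of the one-sided $2$-shift \cite{Nek04}, it is natural to ask which topological full groups share this property. Matui showed that those of irreducible shifts of finite type do \cite{Mat15}, and left open the case of products of such shifts \cite{Mat16}.

Li settled that case in \cite{Li2}. He works with the groupoid $I_l\ltimes\Omega$ of the left regular representation of a left cancellative small category $\fC$ \cite{Spi,Li1}, where $\fC$ has a locally finite Garside family $\fS$. Using Witzel's criterion \cite{Wit}, he shows that type $\F_n$ passes from the groups of units of $\fC$ to the topological full group. His main theorem requires $\fC$ to be right Noetherian, to be right cancellative up to units and to have disjoint minimal common multiples. It also requires the sets $(\fS^{\leq L})^\sharp$ to be closed under left divisors, as well as four conditions called (F), (St), (LCM) and ($\bm t<\bm d$). For higher rank graphs, his result assumes two loops of every colour at every vertex.

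In the setting of self-similar groups, the corresponding statement is that the R\"over--Nekrashevych group $V_d(G)$ is of type $\F_n$ if $G$ is \cite{SWZ}. The converse fails. Nekrashevych proved that $V_d(G)$ is finitely presented for every contracting $G$, and conjectured that it is of type $\F_\infty$ \cite{Nek18}. This was confirmed for Grigorchuk's group in \cite{BM} and for \v Suni\'c groups in \cite{SZ}. Belk, Bleak, Matucci and Zaremsky extended finite presentability to full contracting rational similarity groups and asked whether these are of type $\F_\infty$ \cite[Question~1.2]{BBMZ}.

The aim of this paper is to remove the structural assumptions from Li's theorem and to treat groups of units which are not of type $\F_n$. Here is the main result. We write $\fC^0$ for the objects and $\fC^*$ for the invertible elements of $\fC$.

\begin{introtheorem}\label{A}
Let $\fC$ be a left cancellative small category with finite $\fC^0$ which has a locally finite Garside family. Let $X\subseteq\Omega$ be closed and invariant, and let $Y\subseteq X$ be compact open. Assume that $(I_l\ltimes X)_Y^Y$ has no finite orbit, or that $Y$ is finite. If $\fC^*(\mfv,\mfv)$ is of type $\F_n$ for all $\mfv\in\fC^0$, then $\bmF((I_l\ltimes X)_Y^Y)$ is of type $\F_n$.
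\end{introtheorem}

Theorem~\ref{A} is proved in \S~\ref{s:Gar}. Conditions (St) and ($\bm t<\bm d$) produce two disjoint copies of $Y$ inside $Y$, which rules out finite orbits. So Theorem~\ref{A} contains the statement about topological full groups in \cite[Theorem~5.2]{Li2}. The assumption on orbits holds for every minimal groupoid. It cannot be omitted, because Houghton's groups arise from path categories of finite graphs (see \S~\ref{ss:Houghton}).

\begin{introcor}\label{B}
The group $\bmF(I_l\ltimes\partial\Omega)$ is of type $\F_\infty$ if $\fC$ is a finite cofinal higher rank graph without sources, or a finitely generated Artin--Tits monoid.
\end{introcor}

Corollary~\ref{B} is proved in \S~\ref{ss:kgraphs} and \S~\ref{ss:Artin}. Next we replace the condition on units by a condition on the groupoid. We say that a groupoid is of type $\F_n$ if the Rips complexes of its source fibres satisfy Brown's criterion uniformly. This notion, and the classes of rational, finite-state and contracting groupoids, are defined in \S~\ref{ss:RatDef}.

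\begin{introtheorem}\label{C}
Let $\cG$ be a rational groupoid over an irreducible shift of finite type, and let $Y$ be a non-empty compact open set of units.
\begin{enumerate}
\item[(i)] If $\cG$ is of type $\F_n$, then so is $\bmF(\cG_Y^Y)$.
\item[(ii)] If $\cG$ is finite-state, then $\bmF(\cG_Y^Y)$ is of type $\F_n$ if and only if $\cG$ is.
\item[(iii)] If $\cG$ is contracting, then $\bmF(\cG_Y^Y)$ is of type $\F_\infty$.
\end{enumerate}
\end{introtheorem}

Theorem~\ref{C} is proved in \S~\ref{s:Rat}. We do not prove the converse of (i) for rational groupoids which are not finite-state. Part (iii) settles Nekrashevych's conjecture and the question from \cite{BBMZ} (see \S~\ref{ss:contracting}).

\begin{introcor}\label{D}
Every full contracting rational similarity group is of type $\F_\infty$. In particular, $V_d(G)$ is of type $\F_\infty$ for every contracting self-similar group $G$.
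\end{introcor}

Both theorems rest on one criterion, established in \S~\ref{s:Fn}. Its overall shape is that of Brown's argument \cite{Bro}, combined with Morse theory \cite{BB} and the splitting of descending links used in \cite{FMWZ}. Closely related frameworks are due to Thumann \cite{Thu}, who applies Morse theory to categories, to Witzel \cite{Wit}, and to Farley and Hughes \cite{FH,Far}. There, the connectivity of descending links is a hypothesis or is derived from a supply of contractions in the given complex. The new point here is that this supply can always be created, by attaching finitely many redundant relations chosen with Dickson's lemma. We also do not need the complex itself to be highly connected. It suffices that spheres can be filled after allowing finitely many more types of tiles, and we obtain such fillings by zooming in on the unit space. Zooming in has been used to compute the homology of contracting groupoids, see \cite{Nek25}.

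\section{Categories of tilings}\label{s:Til}

\subsection{The setting of general groupoids}

Throughout, $n\geq1$ and $\cG$ is an ample groupoid with compact Hausdorff unit space $X$. We do not assume that $\cG$ is Hausdorff or effective. All bisections are compact open. For clopen sets $A,A'\subseteq X$, an \emph{embedding} $A\to A'$ is a bisection with source $A$ and range contained in $A'$. Its range is called a \emph{copy} of $A$.

Fix a non-empty clopen set $Y\subseteq X$. Let $\Gamma=\bmF(\cG_Y^Y)$ be the group of bisections with source and range $Y$. Orbits are those of $\cG_Y^Y$. The \emph{type semigroup} consists of the finite formal sums of clopen subsets of $Y$ up to equidecomposability, and carries the algebraic preorder. A clopen set $A$ which embeds in $Y$ has a class $[A]$ in it.

We call $Y$ \emph{properly infinite} if $2[Y]\leq[Y]$. Then every element of the type semigroup is at most $[Y]$, and hence is the class of a clopen subset of $Y$. An integer $N\geq1$ is \emph{admissible} if $N[Y]\leq[Y]$. In that case every orbit meets at least $N$ members of any sufficiently fine clopen partition of $Y$.

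\begin{lemma}\label{lem:pi}
Suppose that $\cV$ is a finite set of clopen sets whose copies in $Y$ form a basis of $Y$. If there is no finite orbit, then $Y$ is properly infinite.
\end{lemma}

\begin{proof}
Let $Q\subseteq Y$ be finite and $k\geq1$. For each $y\in Q$ choose $k$ points in its orbit, such that all chosen points are distinct. This yields neighbourhoods $U_y$ of the points $y\in Q$ which are copies of members of $\cV$ and satisfy $k\sum_y[U_y]\leq[Y]$. The pairs $(Q,k)$ form a directed set, so some subset $\cV'\subseteq\cV$ is cofinally often the set of members used. Then $k\sum_{V\in\cV'}[V]\leq[Y]$ for all $k$, and copies of members of $\cV'$ cover $Y$. By compactness, $2[Y]\leq k\sum_{V\in\cV'}[V]$ for some $k$.
\end{proof}

\subsection{Tile categories}

\begin{definition}
A \emph{tile category} is a small category $\cT$ together with a functor $\alpha\mapsto V_\alpha$, $f\mapsto V_f$ to the category of non-empty clopen subsets of $X$ and embeddings. It is \emph{of type $\F_n$} if it has finitely many isomorphism classes of objects, all morphisms are monomorphisms, every object has finitely many subobjects, and all automorphism groups are of type $\F_n$.
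\end{definition}

The functor need not be faithful. In a tile category of type $\F_n$, every endomorphism $f$ is invertible, because two powers of $f$ define the same subobject.

\begin{definition}
A \emph{tile} is a pair $(\alpha,\phi)$, where $\alpha$ is an object of $\cT$ and $\phi\colon V_\alpha\to Y$ is an embedding. A \emph{tiling} is a finite set of tiles whose ranges partition $Y$. A morphism of tilings $T'\to T$ assigns to each $(\alpha',\phi')\in T'$ a tile $(\alpha,\phi)\in T$ and a morphism $f\colon\alpha'\to\alpha$ with $\phi'=\phi V_f$. We then call $T'$ a \emph{refinement} of $T$.

A tiling is \emph{$N$-rich} if every orbit meets at least $N$ of its tiles. We write $\Til^N(\cT)$ for the category of $N$-rich tilings.
\end{definition}

Refinements of $N$-rich tilings are $N$-rich. The group $\Gamma$ acts on $\Til^N(\cT)$ by composition.

\subsection{Two topological lemmas}

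We write $|\cC|$ for the classifying space of a small category $\cC$. If a group $G$ acts on $\cC$, then the Grothendieck construction satisfies $|G\ltimes\cC|\simeq EG\times_G|\cC|$ \cite{Tho}. A space is \emph{of type $\F_n$} if it is homotopy equivalent to a CW complex with finite $n$-skeleton. The next lemma is a form of Brown's criterion \cite{Bro}.

\begin{lemma}\label{lem:dom}
If the inclusion $B\Gamma^{(n)}\to B\Gamma$ factors up to homotopy through a space of type $\F_n$, then $\Gamma$ is of type $\F_n$.
\end{lemma}

\begin{proof}
The hypothesis is independent of the CW model of $B\Gamma$. By induction on $n$, we may assume that $B\Gamma$ has one vertex and finite $(n-1)$-skeleton. By cellular approximation, the inclusion of $B\Gamma^{(n)}$ is homotopic to a map into a finite subcomplex $K$. Enlarge $K$ so that it contains $B\Gamma^{(n-1)}$ and its track under this homotopy. If $n=1$, then $\pi_1K\to\Gamma$ is onto. If $n\geq2$, then the attaching map of every $n$-cell of $B\Gamma$ is null-homotopic in $K$. So $K\to B\Gamma$ is an isomorphism on $\pi_j$ for all $j<n$.
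\end{proof}

We also need a Morse lemma for categories (compare \cite{Thu}) which allows for automorphisms.

\begin{lemma}\label{lem:Morse}
Let $\cC$ be a small category in which all endomorphisms are invertible. Let $T$ be an object, $G=\Aut(T)$, and let $\cC_0$ be the full subcategory of objects not isomorphic to $T$. Define $\Lk(T)$ as the join of the \emph{lower link} $|\cC_0\downarrow T|$ and the \emph{upper link} $|T\downarrow\cC_0|$. Then $|\cC|$ is the homotopy pushout of
\[
|\cC_0|\longleftarrow EG\times_G\Lk(T)\longrightarrow BG.
\]
In particular, if $\Lk(T)$ is $(n-1)$-connected, then $|\cC_0|\to|\cC|$ is $n$-connected. If $\Lk(T)$ is homotopy equivalent to a finite complex, and $G$ and $|\cC_0|$ are of type $\F_n$, then $|\cC|$ is of type $\F_n$.
\end{lemma}

\begin{proof}
For a small category $\cD$, let $\cD_p$ be the groupoid of strings of $p$ composable morphisms and isomorphisms of such strings. The realization of $p\mapsto|\cD_p|$ is naturally equivalent to $|\cD|$. Indeed, in the other simplicial direction we see the categories of strings of isomorphisms, and each of these is equivalent to $\cD$.

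Let $\cL$ be the join of the categories $\cC_0\downarrow T$ and $T\downarrow\cC_0$. Let $\cL'$ be obtained by inserting $T$ between them. The forgetful functor $G\ltimes\cL'\to\cC$ maps $G\ltimes\cL$ to $\cC_0$. In a string in $\cC$, the objects isomorphic to $T$ are consecutive and joined by isomorphisms. Identifying them with $T$ turns the string into a string in $\cL'$, and this identification is unique up to $G$. So our functor is an equivalence from the complement of $(G\ltimes\cL)_p$ in $(G\ltimes\cL')_p$ to the complement of $(\cC_0)_p$ in $\cC_p$. The resulting square is therefore a homotopy pushout in each degree $p$, and hence after realization. Finally, $|\cL|\simeq\Lk(T)$ and $|\cL'|$ is a cone.

The last two claims follow because $EG\times_G\Lk(T)\to BG$ is a bundle with fibre $\Lk(T)$.
\end{proof}

\section{Finiteness properties of topological full groups}\label{s:Fn}

In this section, $Y$ is finite or properly infinite. Our goal is the following result.

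\begin{theorem}\label{thm:main}
Let $\cT$ be a tile category of type $\F_n$. There are an admissible $N$ and a $\Gamma$-category $\Til^+$ containing $\Til^N(\cT)$ such that $E\Gamma\times_\Gamma|\Til^+|$ is of type $\F_n$.
\end{theorem}

No connectivity is assumed here. We will mostly use the theorem in the following form.

\begin{corollary}\label{cor:crit}
Let $\cT_0\subseteq\dots\subseteq\cT_n$ be tile categories, with $\cT_n$ of type $\F_n$. Suppose that for every admissible $N$, the category $\Til^N(\cT_0)$ is non-empty, and for $0\leq j<n$, every map $S^j\to|\Til^N(\cT_j)|$ is null-homotopic in $|\Til^N(\cT_{j+1})|$. Then $\Gamma$ is of type $\F_n$.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:main} to $\cT_n$. Extending over one orbit of cells at a time, we obtain $\Gamma$-maps $E\Gamma^{(j)}\to|\Til^N(\cT_j)|$ for $j\leq n$. The last of these gives a lift of $B\Gamma^{(n)}\to B\Gamma$ to $E\Gamma\times_\Gamma|\Til^+|$. Now use Lemma~\ref{lem:dom}.
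\end{proof}

\subsection{Adding moves}\label{ss:moves}

We may discard all objects $\alpha$ for which $V_\alpha$ does not embed in $Y$. A \emph{subdivision} of $\alpha$ is a finite family of morphisms $f_i\colon\beta_i\to\alpha$ such that the ranges of the $V_{f_i}$ partition $V_\alpha$. Up to isomorphism, the subdivisions form a finite poset $\Sub(\alpha)$ under refinement. Its greatest element is the trivial subdivision. Call $\alpha$ \emph{indivisible} if there is no other element, and let $I$ be the set of isomorphism classes of indivisible objects.

A non-trivial subdivision consists of non-invertible morphisms. So we can recursively choose positive integer \emph{weights} $\omega(\alpha)$, depending only on isomorphism classes, such that $\sum_i\omega(\beta_i)<\omega(\alpha)$ for every non-trivial subdivision.

If $Y$ is finite, put $N=1$ and $\Til^+=\Til^1(\cT)$. Now assume that $Y$ is properly infinite. Each $m\in\Nz^I$ has a class $[m]=\sum_\alpha m_\alpha[V_\alpha]$ in the type semigroup. Let $H$ be the Grothendieck group of the type semigroup. Let $M$ be the set of minimal elements among the non-zero $e\in\Nz^I$ which vanish in $H$. By Dickson's lemma, every subset of $\Nz^I$ has finitely many minimal elements, so $M$ is finite. Every element of $\Nz^I$ which vanishes in $H$ is a sum of elements of $M$.

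Call $J\subseteq I$ \emph{full} if every orbit meets a copy of $V_\alpha$ for some $\alpha\in J$. By compactness, there is $k\geq1$ such that $\kappa_J=k\sum_{\alpha\in J}\alpha$ satisfies $[Y]\leq[\kappa_J]$ for all full $J$. For $e\in M$ there is $z$ in the type semigroup with $[e]+z=z$. Since $z\leq[Y]\leq[\kappa_J]$, we get
\[
[\kappa_J+e]=[\kappa_J].
\]

A \emph{move} is a pair $\mu=(J,e)$ with $J$ full and $e\in M$. For each move, fix a clopen set $V_\mu\subseteq Y$ of class $[\kappa_J]$. Also fix two tilings $\mu^+$ and $\mu^-$ of $V_\mu$ by indivisible tiles, with multiplicities $\kappa_J+e$ and $\kappa_J$ respectively. Let $\sigma\geq1$ bound the number of tiles in every $\mu^+$, and set
\[
q=n\sigma+1,\qquad N=n+kq\,\#I .
\]
(If $I$ is empty, there are no tilings and nothing to prove.)

We now allow \emph{move tiles} $(\mu,\phi)$ in our tilings, where $\phi\colon V_\mu\to Y$ is an embedding. In a refinement, such a tile is either kept, or replaced by a family of tiles together with an isomorphism of that family to $\phi\mu^+$ or to $\phi\mu^-$. Refinements can be composed because $\mu^\pm$ consist of indivisible tiles. Thus $\mu$ has no non-trivial automorphisms, and $\Sub(\mu)$ is the poset $\mu^+<\mu>\mu^-$.

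Let $\Til^+$ be the category of those tilings which become $N$-rich when every move tile is replaced by its $\mu^-$. Whether an orbit meets a tile $(\alpha,\phi)$ depends only on the class of $\alpha$, and $\mu^+$ has larger multiplicities than $\mu^-$. Hence $\Til^+$ is closed under refinements.

\subsection{Establishing finiteness properties}

Put $\cZ=\Gamma\ltimes\Til^+$. We have to show that $|\cZ|$ is of type $\F_n$. A morphism in $\cZ$ consists of the same data as a refinement, except that compatibility with the embeddings into $Y$ is not required. Indeed, there is a unique element of $\Gamma$ which restores compatibility. This has three consequences.
\begin{itemize}
\item The isomorphism class of a tiling $T$ in $\cZ$ is determined by the multiplicities of its tiles.
\item The group $\Aut(T)$ contains the product of the automorphism groups of the tiles with finite index. So it is of type $\F_n$.
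\item The category $\cZ\downarrow T$ is equivalent to the finite poset $\prod_{t\in T}\Sub(t)$.
\end{itemize}

Let $\omega(T)$ be the sum of the weights of the tiles, where $\omega(\mu)=\omega(\mu^+)>\omega(\mu^-)$. Define the \emph{height}
\[
h(T)=\big(\omega(T),\,-\#\{\text{move tiles of }T\}\big),
\]
ordered lexicographically. A morphism $T'\to T$ satisfies $\omega(T')\leq\omega(T)$. Equality holds exactly if the morphism consists of isomorphisms and of replacements of move tiles by $\mu^+$. So the two ends of a non-invertible morphism have different heights, and all endomorphisms are invertible. Each weight is attained by only finitely many isomorphism classes.

\begin{lemma}\label{lem:sublevel}
For every $\omega_0$, the full subcategory $\cZ_{\leq\omega_0}$ of tilings of weight at most $\omega_0$ has a classifying space of type $\F_n$.
\end{lemma}

\begin{proof}
Add the finitely many isomorphism classes one at a time, such that refinements come first. Then upper links are empty, and lower links are equivalent to finite complexes. Apply Lemma~\ref{lem:Morse}.
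\end{proof}

If $Y$ is finite, then $\omega$ is bounded and Theorem~\ref{thm:main} follows. So assume that $Y$ is properly infinite. The \emph{descending link} of $T$ is its link with respect to the full subcategory of tilings of smaller height.

\begin{proposition}\label{prop:links}
For all but finitely many isomorphism classes of tilings $T$, the descending link of $T$ is $(n-1)$-connected.
\end{proposition}

\begin{proof}
It suffices to show that the lower link or the upper link is $(n-1)$-connected.

\emph{Case 1: $T$ contains a move tile $t$ of type $\mu$.} The lower link consists of the refinements of smaller weight. Let $P=\prod_{t'\neq t}\Sub(t')$, and let $P'\subseteq P$ consist of the elements of non-maximal weight. The lower link is the union of the downward closed posets $\Sub(\mu)\times P'$ and $\{\mu^-\}\times P$. Their intersection $\{\mu^-\}\times P'$ is a deformation retract of the first. So the lower link is homotopy equivalent to $|P|$, which is a cone.

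\emph{Case 2: $T$ has no move tile and at least $n+1$ divisible tiles.} The lower link is $\prod_t\Sub(t)$ with its greatest element removed. By \cite[Proposition~1.9]{Qui}, this is the join of the posets $\Sub(t)$ with their greatest elements removed. At least $n+1$ of these are non-empty, so the join is $(n-1)$-connected.

\emph{Case 3: $T$ has no move tile and at most $n$ divisible tiles.} A \emph{position} consists of a move $\mu$, a subset of $T$ called its block, and an identification of the block with $\mu^+$ by a bijection and isomorphisms in $\cT$. The morphisms from $T$ to tilings of smaller height merge disjoint blocks into move tiles. So the upper link is equivalent to the following simplicial complex $\cK$. Its simplices are the sets of positions with pairwise disjoint blocks for which the merged tiling lies in $\Til^+$.

Let $m\in\Nz^I$ record the multiplicities of the indivisible tiles of $T$. There are only finitely many possibilities for the image of $m$ in $H$. By Dickson's lemma, $m$ is the sum of a vector from a fixed finite set and of elements of $M$. So, after excluding finitely many isomorphism classes, there is $e\in M$ with
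\[
m\geq Ke,\qquad\text{where }K=N+(n+q)\sigma .
\]
Every orbit meets at least $N-n=kq\,\#I$ indivisible tiles. Hence $J=\{\alpha\in I: m_\alpha\geq kq\}$ is full. Since $K\geq q(k+1)$, we have $m\geq q(\kappa_J+e)$. So there are positions $v_1,\dots,v_q$ of the move $(J,e)$ with pairwise disjoint blocks.

Let $\cK'$ be the complex of all sets $\tau\cup\tau'$ of positions with pairwise disjoint blocks, where $\tau'\subseteq\{v_1,\dots,v_q\}$ and $\tau$ is a possibly empty simplex of $\cK$ with at most $n$ vertices, none of which is a $v_i$. We claim that $\cK'\subseteq\cK$. Replace $\mu^+$ by $\mu^-$ at all positions in $\tau\cup\tau'$. Every class in the support of $e$ retains multiplicity at least $K-(n+q)\sigma=N$. All other multiplicities are the same as for $\tau$ alone. So the result is $N$-rich, which proves the claim.

The blocks of such a $\tau$ contain at most $n\sigma<q$ tiles, so they miss the block of some $v_i$. Thus $\cK'$ is covered by the stars of the $v_i$. Any intersection of these stars is a cone, with any of the $v_i$ involved as apex. By the nerve theorem \cite{Bjo}, $\cK'$ is contractible. It contains the $(n-1)$-skeleton of $\cK$, so $\cK$ is $(n-1)$-connected.
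\end{proof}

The last step is a variant of an argument going back to \cite[Lemma~4.20]{Bro}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $\omega_0$ larger than the weights of the exceptions in Proposition~\ref{prop:links}. Add the remaining isomorphism classes to $\cZ_{\leq\omega_0}$ in order of height. By Lemma~\ref{lem:Morse}, the map $|\cZ_{\leq\omega_0}|\to|\cZ|$ is $n$-connected. So, up to homotopy, $|\cZ|$ arises from $|\cZ_{\leq\omega_0}|$ by attaching cells of dimension greater than $n$. Now apply Lemma~\ref{lem:sublevel}.
\end{proof}

\section{Tilings attached to Garside categories}\label{s:Gar}

Let $\fC$ be a left cancellative small category with finite $\fC^0$. We follow the conventions of \cite{Li2}, and write $a\preceq b$ if $b\in a\fC$. Let $\fS$ be a Garside family \cite{Deh} which is locally finite, meaning that $\mfv\fS$ is finite for all $\mfv\in\fC^0$. Put $\Sigma=\fS\fC^*\cup\fC^*$. We only use the following parts of the definition of a Garside family (see \cite[\S~3]{Li2}).
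\begin{itemize}
\item $\Sigma$ generates $\fC$ and is closed under right divisors.
\item If $s,t\in\Sigma$ and $s,t\preceq c$, then there is $r\in\Sigma$ with $s,t\preceq r\preceq c$.
\end{itemize}
In particular, $\fC^*\Sigma\fC^*=\Sigma$. When only divisibility matters, we identify $a$ with the principal ideal $a\fC$. With this convention, the sets $a\Sigma^m$ are finite, increase with $m$, and exhaust $a\fC$.

\subsection{Normal forms and cylinders}

A \emph{filter} is a non-empty directed subset of $(\fC,\preceq)$ which is closed under left divisors. An example is the set $\chi_c$ of left divisors of $c\in\fC$. If $\chi$ is a filter and $a\in\chi$, then $\chi\cap a\Sigma$ is finite and directed. Let $\Delta_\chi a$ be its greatest element. Iterating $\Delta_\chi$ produces the normal forms of filters from \cite{Li1}.

\begin{lemma}\label{lem:Delta}
Let $a,b\in\chi$ and $m\geq1$. If $b\in a\Sigma^m$, then $\Delta_\chi b\in(\Delta_\chi a)\Sigma^m$. In particular, $\Delta_\chi$ preserves $\preceq$. Moreover, $\Delta_\chi^ma$ is the greatest element of $\chi\cap a\Sigma^m$.
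\end{lemma}

\begin{proof}
For the first claim, it suffices to treat $m=1$. Then $a\preceq b\preceq\Delta_\chi a$. Closure under right divisors gives $\Delta_\chi a\in b\Sigma$. Hence $b\preceq\Delta_\chi a\preceq\Delta_\chi b$, and closure under right divisors gives $\Delta_\chi b\in(\Delta_\chi a)\Sigma$.

For the last claim, let $b\in\chi\cap b'\Sigma$ with $b'\in a\Sigma^{m-1}$. By induction, $b\preceq\Delta_\chi b'\preceq\Delta_\chi^ma$.
\end{proof}

If $a,b\in\mfv\Sigma^m$ both divide $c$, then they divide $\Delta_{\chi_c}^m\mfv$, which divides $c$ and lies in the finite set $\mfv\Sigma^m$. So $\fC$ is finitely aligned, and we can use the following description of $I_l\ltimes\Omega$ from \cite[\S~2]{Li1}. Points of $\Omega$ may be viewed as filters. The topology is generated by the sets $\{\chi:a\in\chi\}$ and their complements. Every arrow has the form $[cd^{-1},\chi]$ with $d\in\chi$, where $cd^{-1}$ is the partial bijection $dx\mapsto cx$ of $\fC$. Two such partial bijections define the same arrow at $\chi$ if and only if they agree on $z\fC$ for some $z\in\chi$.

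Let $X\subseteq\Omega$ be closed and invariant, let $\cG=I_l\ltimes X$, and put $X(a)=\{\chi\in X:a\in\chi\}$. For $\chi\in X(a)$ and $m\geq1$, define the \emph{cylinder}
\[
Z_m(a,\chi)=\{\chi'\in X:\chi'\cap a\Sigma^m=\chi\cap a\Sigma^m\}
=\{\chi'\in X(a):\Delta^m_{\chi'}a=\Delta^m_\chi a\}.
\]
For fixed $m$, the cylinders form a finite clopen partition of $X(a)$. For fixed $\chi$, they decrease to $\{\chi\}$.

\begin{lemma}\label{lem:cyl}
Let $a\preceq b$, $\chi\in X(b)$, $m\geq1$ and $k\geq0$. Then $Z_m(b,\chi)\subseteq Z_m(a,\chi)$ and $Z_{k+m}(a,\chi)=Z_m(\Delta_\chi^ka,\chi)$.
\end{lemma}

\begin{proof}
Since $\Delta_\chi^ma\preceq\Delta_\chi^mb$, the set $\chi\cap a\Sigma^m$ consists of the elements of $a\Sigma^m$ which divide $\Delta_\chi^mb$. So it is determined by $\Delta^m_\chi b$, which gives the first claim.

In the second claim, ``$\subseteq$'' is clear. Let $\chi'\in Z_m(\Delta_\chi^ka,\chi)$. By the first claim, $\chi'\in Z_1(\Delta_\chi^ja,\chi)$ for all $j\leq k$. By induction, $\Delta_{\chi'}^ja=\Delta_\chi^ja$ for all $j\leq k$. Hence $\Delta_{\chi'}^{k+m}a=\Delta_\chi^{k+m}a$.
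\end{proof}

It follows that every cylinder is a copy of one of the finitely many sets $Z_1(\mfv,\chi)$ with $\mfv\in\fC^0$. So Lemma~\ref{lem:pi} applies, and in the situation of Theorem~\ref{A} the set $Y$ is finite or properly infinite.

\subsection{The tile categories}

Let $L\geq1$. An \emph{$L$-label} is a finite set $F$ of principal ideals which has a least element $a_F$ with respect to $\preceq$ and satisfies $F\subseteq a_F\Sigma^L$.

\begin{definition}
The objects of $\cT_L^\infty$ are the pairs $(F,A)$, where $F$ is an $L$-label and $A$ is a non-empty clopen subset of $\bigcap_{a\in F}X(a)$. We put $V_{(F,A)}=A$. A morphism $(F',A')\to(F,A)$ is a partial bijection $\theta=ca_{F'}^{-1}$ with $\theta(F')\subseteq F$ and $\theta.A'\subseteq A$. We put $V_\theta=[\theta,A']$.

The full subcategory $\cT_L\subseteq\cT_L^\infty$ consists of the pairs for which $A$ is a union of cylinders $Z_L(a_F,\chi)$.
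\end{definition}

We have $\cT_L\subseteq\cT_{L+1}$ and $\cT_L^\infty\subseteq\cT^\infty_{L+1}$.

\begin{lemma}\label{lem:type}
If all the groups $\fC^*(\mfv,\mfv)$ are of type $\F_n$, then $\cT_L$ is of type $\F_n$.
\end{lemma}

\begin{proof}
Every object is isomorphic to one with $a_F=\mfv\in\fC^0$, and there are finitely many of these. The group $\fC^*(\mfv,\mfv)$ permutes the objects with $a_F=\mfv$, and $\Aut(F,A)$ is the stabilizer of $(F,A)$. So it has finite index. Morphisms are injective maps $a_{F'}\fC\to a_F\fC$, and hence monomorphisms. A subobject of $(F,A)$ is determined by the pair $(\theta(F'),\theta.A')$. Here $\theta(F')\subseteq F$, and $\theta.A'$ is a union of cylinders $Z_L(a,\chi)$ for some $a\in F$. This leaves finitely many possibilities.
\end{proof}

Fix an admissible $N$. We now define functors which zoom in. Let $J$ be $\{k\}$ or $\{k,k+1\}$ with $k\geq0$, and let $p\geq L+\max J$. For a tiling in $\Til^N(\cT_L^\infty)$, let $\Phi_{J,p}$ replace every tile $((F,A),\phi)$ by the tiles
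\[
\Big(\Big(\bigcup_{j\in J}\Delta_\chi^jF,\ A\cap Z_p(a_F,\chi)\Big),\ \phi|_{A\cap Z_p(a_F,\chi)}\Big),\qquad\chi\in A.
\]
The new label depends only on $Z_p(a_F,\chi)$, because $b\Sigma^j\subseteq a_F\Sigma^p$ for $b\in F$ and $j\in J$. Its least element is $\Delta_\chi^ka_F$. By Lemma~\ref{lem:Delta}, it is an $L$-label if $J=\{k\}$, and an $(L+1)$-label otherwise.

A morphism $\theta\colon(F',A')\to(F,A)$ satisfies $\theta\Delta_\chi=\Delta_{\theta.\chi}\theta$ on $\chi\cap a_{F'}\fC$. By Lemma~\ref{lem:cyl}, it also satisfies $\theta.Z_p(a_{F'},\chi)\subseteq Z_p(a_F,\theta.\chi)$. So restricting $\theta$ makes $\Phi_{J,p}$ a functor. Lemma~\ref{lem:cyl} also gives:
\begin{equation}\label{e:depth}
\parbox{0.85\textwidth}{If $A$ is a union of cylinders $Z_m(a_F,\chi)$ and $k+L+1\geq\max(m,p)$, then the new tiles lie in $\cT_{L+1}$.}
\end{equation}
Inclusions of ideals give natural transformations
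\begin{equation}\label{e:zigzag}
\id\leftarrow\Phi_{\{0\},L},\qquad
\Phi_{\{k\},k+L}\leftarrow\Phi_{\{k\},k+L+1}\to\Phi_{\{k,k+1\},k+L+1}\leftarrow\Phi_{\{k+1\},k+1+L}.
\end{equation}
So all functors in \eqref{e:zigzag} are homotopic to the inclusion $|\Til^N(\cT_L^\infty)|\to|\Til^N(\cT_{L+1}^\infty)|$. By \eqref{e:depth}, the homotopies map $|\Til^N(\cT_L)|$ into $|\Til^N(\cT_{L+1})|$.

\subsection{Filling spheres}

\begin{lemma}\label{lem:fill}
Every map $S^j\to|\Til^N(\cT_L^\infty)|$ is null-homotopic in $|\Til^N(\cT_{L+1}^\infty)|$.
\end{lemma}

\begin{proof}
The map lands in a finite simplicial subset $D$ of the nerve. Call a tiling \emph{standard} if all its embeddings are inclusions, and call a morphism of standard tilings standard if all its partial bijections are identity maps. Standard tilings and standard morphisms form a poset. We first show that for large $k$, the diagram $\Phi_{\{k\},k+L}|_D$ is isomorphic to a diagram in this poset.

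For each tile $((F,A),\phi)$ occurring in $D$, choose a finite clopen partition $A=\coprod_iA_i$ with $\phi|_{A_i}=[\lambda_i,A_i]$ and $\lambda_i=c_id_i^{-1}$. Let $\theta\colon(F',A')\to(F,A)$ occur in an edge of $D$. Then $\lambda'_{i'}$ and $\lambda_i\theta$ define the same arrows on the compact set $A'_{i'}\cap\theta^{-1}.A_i$. Every $z\in\chi$ divides $\Delta_\chi^ka_F$ for large $k$, and this then holds on a neighbourhood of $\chi$. So by compactness, the following hold for all large $k$.
\begin{itemize}
\item Each new tile lies in a single $A_i$, and $d_i\preceq\Delta_\chi^ka_F$ for $\chi\in A_i$.
\item For $\chi'\in A'_{i'}\cap\theta^{-1}.A_i$, the maps $\lambda'_{i'}$ and $\lambda_i\theta$ agree on $(\Delta^k_{\chi'}a_{F'})\fC$.
\end{itemize}
By the first property, the restriction of $\lambda_i$ to $(\Delta_\chi^ka_F)\fC$ is an isomorphism from the new tile to a tile whose embedding is an inclusion. By the second, these isomorphisms turn all edges into standard morphisms.

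It remains to contract a finite poset $D'$ of standard tilings with $L$-labels. Filters are directed and $Y$ is compact. So there is a clopen partition $\mathcal P$ of $Y$, finer than all tilings in $D'$, and for each $A\in\mathcal P$ there is $c_A\in\fC$ with the following properties: $A\subseteq X(c_A)$, and all elements of all labels occurring on $A$ divide $c_A$. Cutting all tiles along $\mathcal P$ and keeping their labels is an order-preserving map which lies below the inclusion of $D'$.

Now apply $\Delta_{\chi_{c_A}}$ to the labels on $A$, simultaneously for all $A\in\mathcal P$. The inclusions
\[
F\subseteq F\cup\Delta_{\chi_{c_A}}F\supseteq\Delta_{\chi_{c_A}}F
\]
give a homotopy through $(L+1)$-labels, which ends at $L$-labels by Lemma~\ref{lem:Delta}. After finitely many repetitions every label on $A$ equals $\{c_A\}$, so the map is constant. We have only refined partitions, so all tilings remain $N$-rich.
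\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
We may assume $Y\neq\emptyset$. We apply Corollary~\ref{cor:crit} to $\cT_1\subseteq\dots\subseteq\cT_{n+1}$. These tile categories are of type $\F_n$ by Lemma~\ref{lem:type}. For large $k$, the cylinders $Z_{k+1}(\mfv,\chi)$ with $\chi\in Y$, labelled by $\{\Delta^k_\chi\mfv\}$, form an object of $\Til^N(\cT_1)$.

Take a map $S^j\to|\Til^N(\cT_L)|$. By Lemma~\ref{lem:fill}, it has a null-homotopy in $|\Til^N(\cT^\infty_{L+1})|$, and this involves only finitely many tiles. The functor $\Phi_{\{k\},k+L+1}$ is defined on $\Til^N(\cT_{L+1}^\infty)$. For large $k$ it maps our null-homotopy into $|\Til^N(\cT_{L+1})|$, by the same application of Lemma~\ref{lem:cyl} as in \eqref{e:depth}. By \eqref{e:zigzag}, its restriction to $|\Til^N(\cT_L)|$ is homotopic to the inclusion into $|\Til^N(\cT_{L+1})|$. So the original map is null-homotopic in $|\Til^N(\cT_{L+1})|$.
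\end{proof}

\section{Rational groupoids}\label{s:Rat}

\subsection{The setting}\label{ss:RatDef}

Let $\sE$ be a finite strongly connected graph with at least one edge which is not a single cycle. Let $X$ be its space of infinite paths. For a finite path $w$, possibly a vertex, let $Z(w)$ be the set of infinite paths with prefix $w$. Let $S_w$ be the bisection $x\mapsto wx$ of the groupoid of the shift. We consider ample groupoids $\cG$ with unit space $X$ which contain the groupoid of the shift as an open subgroupoid. Such a groupoid is minimal, and every non-empty clopen set $Y$ is properly infinite. A tiling is $N$-rich if and only if it has at least $N$ tiles.

Let $B$ be a bisection and $Z(w)\subseteq\rms(B)$. For all but finitely many such $w$, the points of $B.Z(w)$ start at the same vertex, and so they have a longest common prefix $u$. As in \cite{BBMZ}, we call $B|_w=S_u^{-1}BS_w$ a \emph{local action} of $B$.

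\begin{definition}
The groupoid $\cG$ is \emph{rational} if every bisection has finitely many local actions. It is \emph{contracting} if there is a finite set $\cN$ of bisections such that, for every bisection $B$, we have $B|_w\in\cN$ for all but finitely many $w$. It is \emph{finite-state} if for every bisection $B$, the set of \emph{states} $S_v^{-1}BS_w$ with $|v|=|w|$ is finite.
\end{definition}

Contracting groupoids are clearly rational, and so are finite-state groupoids. Indeed, suppose that the sources of all states of $B$ are unions of cylinders of length $c$. Then for $|w''|=c$, we have $B|_{w'w''}=B'|_{w''}$ for some state $B'$ of $B$.

Below, $C$ and its variants denote compact open subsets of $\cG$ with $X\subseteq C=C^{-1}$. For $x\in X$, let $P_C(x)$ be the poset of non-empty finite sets $F\subseteq\rms^{-1}(x)$ with $FF^{-1}\subseteq C$. This is the face poset of a Rips complex.

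\begin{definition}
The groupoid $\cG$ is \emph{of type $\F_n$} if for every $C$ there is $C'\supseteq C$ such that, for all $x\in X$ and $j<n$, every map $S^j\to|P_C(x)|$ is null-homotopic in $|P_{C'}(x)|$.
\end{definition}

For groups, this is Brown's characterization of type $\F_n$ \cite{Bro}.

\subsection{Atlases}

An \emph{atlas} is a finite partition of $Y$ into non-empty clopen \emph{pieces} $A$, together with non-empty finite sets $F_A$ of bisections with source $A$, called \emph{charts}. Its \emph{transitions} are the bisections $f'f^{-1}$ with $f,f'\in F_A$. We write $T'\leq T$ if every piece $A'$ of $T'$ lies in a piece $A$ of $T$ and $F_{A'}\supseteq F_A|_{A'}$. Any two atlases have a greatest lower bound $T\wedge T'$. For $x\in Y$, let $\ev_x(T)$ be the set of germs at $x$ of the charts of $T$. The map $\ev_x$ reverses the order.

Fix $N\geq1$, and consider only atlases with at least $N$ pieces. \emph{The sets of bisections and compact sets chosen in the following two lemmas do not depend on $N$.} For a finite set $\cB$ of bisections, let $\cR_\cB$ be the poset of atlases whose transitions belong to $\cB$. Let $\cR^C$ be the poset of atlases whose transitions are contained in $C$.

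Define a tile category $\cT_\cB$ as follows. Its objects are the pairs $(V,F)$, where $F$ is a set of bisections with source $V\neq\emptyset$ such that $\id_V\in F$ and $FF^{-1}\subseteq\cB$. A morphism $(V',F')\to(V,F)$ is an embedding $\theta\colon V'\to V$ with $F\theta\subseteq F'$. This category is finite and its morphisms are monomorphisms, so it is of type $\F_n$ for all $n$. Send a tile $((V,F),\phi)$ to the piece $\phi.V$ with charts $F\phi^{-1}$. This gives a $\Gamma$-equivariant equivalence $\Til^N(\cT_\cB)\to\cR_\cB$.

\begin{lemma}\label{lem:local}
Let $C'\supseteq C$. Suppose that for all $x\in Y$, every map $S^j\to|P_C(x)|$ is null-homotopic in $|P_{C'}(x)|$. Then every map $S^j\to|\cR^C|$ is null-homotopic in $|\cR^{C'}|$.
\end{lemma}

\begin{proof}
The map lands in a finite subposet $D$. For $x\in Y$, its composite with $\ev_x$ is null-homotopic in a finite subposet $D_x\subseteq P_{C'}(x)$ containing $\ev_x(D)$. Extend each arrow $g$ occurring in $D_x$ to a bisection $f_g$ whose source is a clopen neighbourhood $U_x$ of $x$. After shrinking $U_x$, we may assume the following.
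\begin{itemize}
\item $f_{g'}f_g^{-1}\subseteq C'$ whenever $g'g^{-1}\in C'$.
\item $U_x$ lies in one piece of each $T\in D$, and every chart of that piece with germ $g$ at $x$ restricts to $f_g$.
\end{itemize}
Partition $Y$ into finitely many non-empty clopen sets $A_i\subseteq U_{x_i}$. Restricting the $f_g$ to the $A_i$ defines an order-reversing map $\prod_iD_{x_i}\to\cR^{C'}$. Its composite with $(\ev_{x_i})_i$ sends $T$ to the restriction of $T$ to $\{A_i\}$, which lies below $T$. So the inclusion of $D$ is homotopic to a map which factors through $\prod_iD_{x_i}$, where our sphere is null-homotopic.
\end{proof}

\subsection{Zooming in}

Different charts of a piece may read a point at different speeds. We synchronize them using a non-atomic Borel probability measure $\nu$ on $X$ with full support.

Let $k\geq0$ and $0<\varepsilon\leq1$. For a chart $f$ with source $A$ and $x\in A$, let $w(f,x)$ be the shortest prefix $w$ of $f.x$ with
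\[
|w|\geq k\quad\text{and}\quad\nu(f^{-1}.Z(w))\leq\varepsilon .
\]
Define the atlas $\Theta_{k,\varepsilon}T$ by cutting each piece $A$ of $T$ according to the values of $(w(f,x))_{f\in F_A}$, and replacing each chart $f$ by the restriction of $S_{w(f,x)}^{-1}f$.

The map $\Theta_{k,1}$ deletes $k$ edges in every chart, so it preserves the order. For general $\varepsilon$, the map $\Theta_{k,\varepsilon}$ preserves the order among atlases in which all ranges of charts are unions of cylinders of length $k$. For any $k'\geq k$, on a given finite set of atlases we have $\Theta_{k,\varepsilon}=\Theta_{k',\varepsilon}$ for all small $\varepsilon$. Hence $\Theta_{k,\varepsilon}$ preserves the order on any given finite set of atlases once $\varepsilon$ is small.

For a finite set $\cB_0$ of bisections, let $\widehat{\cB_0}$ be the finite set of restrictions of members of $\cB_0$ to intersections of sources of members of $\cB_0$. We will use the following observation.
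\begin{equation}\label{e:hat}
\parbox{0.85\textwidth}{If the charts of a piece are the restrictions of bisections $h_i$ to $\bigcap_i\rms(h_i)$, and all $h_ih_j^{-1}$ lie in $\cB_0$, then its transitions lie in $\widehat{\cB_0}$.}
\end{equation}

\begin{lemma}\label{lem:zoom}
Let $\cG$ be rational, and let $\cB$ and $\cN$ be finite sets of bisections.
\begin{enumerate}
\item[(i)] There are $k$ and a finite set $\cB'\supseteq\cB$ such that, for every $\varepsilon$ and every finite $D\subseteq\cR_\cB$, the map $\Theta_{k,\varepsilon}\colon|D|\to|\cR_{\cB'}|$ is defined and homotopic to the inclusion.
\item[(ii)] There is a finite set $\cB''$ with the following property. Let $T$ be an atlas such that every transition $B$ satisfies $B|_w\in\cN$ for all but finitely many $w$. Then for every $k$, we have $\Theta_{k,\varepsilon}T\in\cR_{\cB''}$ for all small $\varepsilon$.
\end{enumerate}
\end{lemma}

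\begin{proof}
For (i), choose $k$ such that the ranges of all members of $\cB$ are unions of cylinders of length $k$. For (ii), we may increase $k$ and assume the same for the ranges of the charts of $T$.

Let $B=f'f^{-1}$ be a transition, and put $w=w(f,x)$ and $v=w(f',x)$. Write $w^-$ and $v^-$ for these paths with the last edge removed. The minimality of $w$ and $v$ gives
\begin{equation}\label{e:tight}
B.Z(w^-)\not\subseteq Z(v)\ \text{ if }|w|>k,\qquad Z(v^-)\not\subseteq B.Z(w)\ \text{ if }|v|>k.
\end{equation}
The cylinder $Z(v)$ meets the clopen set $B.Z(w)$. So by the second condition, only finitely many $v$ can occur for given $B$ and $w$.

Now let $w=w^-e$ be so long that $|w|>k$ and $B|_{w^-}=S_u^{-1}BS_{w^-}$ is defined. Both $u$ and $v$ are prefixes of $f'.x$. By the first condition in \eqref{e:tight}, we have $v=uv'$ with $|v'|\geq1$. Hence
\[
S_v^{-1}BS_w=S_{v'}^{-1}\,B|_{w^-}\,S_e .
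\]
If $|v|>k$, the second condition bounds $|v'|$ in terms of the clopen set $B|_{w^-}.Z(e)$. Otherwise $|v'|\leq k$.

In the situation of (ii), for small $\varepsilon$ we have $|v|>k$ and $B|_{w^-}\in\cN$. So the bisections $S_v^{-1}BS_w$ lie in a finite set which depends only on $\cN$, and (ii) follows from \eqref{e:hat}.

In the situation of (i), rationality shows that all $S_v^{-1}BS_w$ lie in a finite set $\cB_0$ which depends only on $\cB$. It remains to construct the homotopy. Let $1=\varepsilon_0>\varepsilon_1>\dots$ enumerate $1$ and the positive numbers $\nu(f^{-1}.Z(w))$, where $f$ is a chart occurring in $D$. This sequence tends to $0$, and on $D$ every $\Theta_{k,\varepsilon}$ equals one of the maps $\Theta_i=\Theta_{k,\varepsilon_i}$. Extending a path by $\#\sE^0$ edges makes its cylinder strictly smaller. So passing from $\varepsilon_i$ to $\varepsilon_{i+1}$ extends each $w(f,x)$ by at most $\#\sE^0$ edges. By \eqref{e:hat}, the transitions of $T\wedge\Theta_0T$ and of all $\Theta_iT\wedge\Theta_{i+1}T$ lie in a finite set which depends only on $\cB$. Now
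\[
T\geq T\wedge\Theta_0T\leq\Theta_0T\geq\Theta_0T\wedge\Theta_1T\leq\Theta_1T\geq\cdots
\]
is a zigzag of order-preserving maps on $D$, which proves (i).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}~(i) and (iii)]
Partition $Y$ into small cylinders $Z(w)$, each with the single chart $S_w^{-1}$. This shows that $\cR_\cB\neq\emptyset$ for all $N$ if $\cB$ contains the identities of the vertex cylinders. By Corollary~\ref{cor:crit}, it suffices to find for each $\cB$ a larger finite set $\cB_1$, independent of $N$, such that every map $S^j\to|\cR_\cB|$ with $j<n$ is null-homotopic in $|\cR_{\cB_1}|$.

For (i), choose $C\supseteq\bigcup\cB$, and let $C'$ be as in the definition of type $\F_n$. Write $C'$ as a finite union of bisections, and let $\cN$ be the finite set of their local actions. A bisection $B\subseteq C'$ agrees locally with one of these, so $B|_w\in\cN$ for all but finitely many $w$. By Lemma~\ref{lem:local}, our sphere is null-homotopic in a finite subposet of $\cR^{C'}$.

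For (iii), let $\cN$ be as in the definition of a contracting groupoid. Our sphere lies in a finite subposet. After adjoining a lower bound to it, the sphere is null-homotopic in a finite poset of atlases.

In both cases, take $k$, $\cB'$ and $\cB''$ from Lemma~\ref{lem:zoom}. For small $\varepsilon$, the map $\Theta_{k,\varepsilon}$ carries the null-homotopy into $|\cR_{\cB''}|$. It changes the sphere only by a homotopy in $|\cR_{\cB'}|$. So $\cB_1=\cB'\cup\cB''$ works.
\end{proof}

\subsection{The converse}

\begin{lemma}\label{lem:conv}
Suppose that $\Gamma$ is of type $\F_n$. For every $\cB$ there are $N$ and $C'$ such that, for all $x\in Y$ and $j<n$, the composite of any map $S^j\to|\cR_\cB|$ with $\ev_x$ is null-homotopic in $|P_{C'}(x)|$.
\end{lemma}

\begin{proof}
Take $N$ and $\Til^+$ from Theorem~\ref{thm:main} for $\cT_\cB$. Then $E\Gamma\times|\Til^+|$ is $\Gamma$-homotopy equivalent to a free $\Gamma$-CW complex $W$ with cocompact $n$-skeleton.

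Let $Q_C$ be the poset of families $(F_y)_{y\in Y}$ with $F_y\in P_C(y)$ such that $\bigcup_yF_y$ is contained in a compact subset of $\cG$. The group $\Gamma$ acts on $Q_C$. The union $Q=\bigcup_CQ_C$ is directed, so $|Q|$ is contractible.

For $T\in\Til^+$, let $\rho_y(T)$ be the union of the sets $\ev_y(T')$, where $T'$ runs through the refinements of $T$ without move tiles. The category $\cT_\cB$ is finite and there are finitely many moves. So on a tile with embedding $\phi$, all charts which occur have the form $\psi\phi^{-1}$ with $\psi$ in a fixed finite set of bisections. Hence $\rho=(\rho_y)_y$ is a $\Gamma$-equivariant functor $\Til^+\to Q_C$ for some $C$. It induces a $\Gamma$-map $W\to|Q_C|$.

Choose $E\Gamma$ with cocompact $n$-skeleton, a cellular $\Gamma$-map $W\to E\Gamma$ and a $\Gamma$-map $E\Gamma\to|Q|$. Their composite is $\Gamma$-homotopic to $\rho$. By cocompactness, some $|Q_{C'}|$ with $C'\supseteq C$ contains both the image of $E\Gamma^{(n)}$ and the homotopy on $W^{(n-1)}$. Since $E\Gamma^{(n)}$ is $(n-1)$-connected, $\rho$ sends spheres of dimension less than $n$ to spheres which are null-homotopic in $|Q_{C'}|$. So the same holds for $\rho_x$ and $|P_{C'}(x)|$.

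Finally, on a chain $T_0\leq\dots\leq T_p$ in $\cR_\cB$, both $\rho_x$ and $\ev_x$ take values in the cone of non-empty subsets of $\rho_x(T_p)$. By the carrier lemma \cite{Bjo}, they are homotopic.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}~(ii)]
In view of (i), assume that $\Gamma$ is of type $\F_n$. Write a given $C$ as a finite union of bisections, and let $\cB_0$ be the finite set of their states. Take $N$ and $C'$ from Lemma~\ref{lem:conv} for $\cB=\widehat{\cB_0}$. The poset $P_C(x)$ depends only on the orbit of $x$ up to right translation, so we may assume $x\in Y$.

Let $D\subseteq P_C(x)$ be finite. As in Lemma~\ref{lem:local}, extend the arrows in $D$ to charts on a small neighbourhood of $x$. Cut the rest of $Y$ into at least $N$ fixed pieces with identity charts. This gives an order-reversing map $\iota\colon D\to\cR^C$ such that $\ev_x\iota$ is the inclusion of $D$. For large $k$, the non-empty states $S_v^{-1}BS_w$ with $|v|=|w|=k$ of the transitions $B$ in $\iota(D)$ lie in $\cB_0$. By \eqref{e:hat}, we get $\Theta_{k,1}\iota(D)\subseteq\cR_\cB$.

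For $F\in D$ and $i\geq0$, put $F^{(i)}=\ev_x\Theta_{i,1}\iota(F)$. Then $F^{(0)}=F$ and $F^{(i)}(F^{(i)})^{-1}\subseteq\bigcup\cB_0$ for all $i$. So all the sets $F^{(i)}\cup F^{(i+1)}$ lie in $P_{C''}(x)$, for some $C''\supseteq C\cup C'$ which depends only on $C$. Hence the inclusion of $D$ is homotopic in $|P_{C''}(x)|$ to the map $F\mapsto F^{(k)}$. This map factors through $\ev_x$ on $\cR_\cB$. By Lemma~\ref{lem:conv}, all spheres of dimension less than $n$ in $|D|$ are null-homotopic in $|P_{C''}(x)|$.
\end{proof}

\section{Examples}

Note that a minimal groupoid with a finite orbit has a finite unit space. So Theorem~\ref{A} applies whenever $I_l\ltimes X$ is minimal.

\subsection{Higher rank graphs}\label{ss:kgraphs}

Let $\fC$ be a $k$-graph with finitely many vertices and edges. The paths of non-zero degree at most $(1,\dots,1)$ form a finite Garside family \cite[\S~7.1]{Li2}, and $\fC^*=\fC^0$. So $\bmF((I_l\ltimes X)_Y^Y)$ is of type $\F_\infty$ whenever there is no finite orbit.

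If $\fC$ has no sources, then $I_l\ltimes\partial\Omega$ is the path groupoid of $\fC$, which is minimal if $\fC$ is cofinal \cite{KP}. This proves the first half of Corollary~\ref{B}. It applies, for instance, to the strongly connected $2$-graphs arising from affine buildings in \cite{RS}. Their coordinate matrices have entries in $\{0,1\}$, so they do not satisfy the loop condition of \cite{Li2}.

\subsection{Artin--Tits monoids}\label{ss:Artin}

Let $\fC$ be a left cancellative monoid with a finite Garside family. Every non-empty open subset of $\partial\Omega$ contains a maximal filter, and therefore contains a set $\partial\Omega(a)=a.\partial\Omega$ (see \cite[\S~2]{Li1}). Such a set meets every orbit, so $I_l\ltimes\partial\Omega$ is minimal. Thus $\bmF(I_l\ltimes\partial\Omega)$ is of type $\F_n$ whenever $\fC^*$ is.

Every finitely generated Artin--Tits monoid has a finite Garside family \cite{DDH} and has no non-trivial units. This completes the proof of Corollary~\ref{B}.

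\subsection{Zappa--Sz\'ep products}

Let a groupoid $\fG$ act self-similarly on $\fC$ such that $\fG.\fS\subseteq\fS\fC^*$. Then $\fS$ is a locally finite Garside family in $\fC\bowtie\fG$ \cite[\S~7.2]{Li2}. So Theorem~\ref{A} applies to $\fC\bowtie\fG$, with no assumption of faithfulness or right cancellation.

\subsection{Contracting groups}\label{ss:contracting}

\begin{proof}[Proof of Corollary~\ref{D}]
Let $G$ be a contracting self-similar group acting on the $d$-ary tree. Then $V_d(G)$ is the topological full group of the groupoid of germs of the maps $S_vgS_w^{-1}$ with $g\in G$. Every bisection is a finite disjoint union of such maps, so its local actions $B|_w$ lie in the nucleus of $G$ for all long $w$. Hence Theorem~\ref{C}~(iii) applies.

More generally, let $G$ be a full contracting rational similarity group \cite[\S~2]{BBMZ}. So $G$ is a group of homeomorphisms of a clopen subset of the path space of a finite graph, with the following properties.
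\begin{itemize}
\item Every sufficiently long path ends in an irreducible subgraph $\sE$.
\item $G$ realizes every prefix replacement between proper subcylinders of its domain.
\item $G$ contains every homeomorphism which agrees locally with elements of $G$.
\item There is a finite set which contains $g|_w$ for each $g\in G$ and all but finitely many $w$.
\end{itemize}
Cut the domain into long cylinders, and move these by prefix replacements to disjoint cylinders in the path space $X$ of $\sE$. This does not change the local actions at long paths. So we may assume that $G$ acts on a clopen set $Y\subseteq X$. Let $\cG$ be the groupoid of germs generated by $G$ and the shift. By the second property, $\cG_Y^Y$ is the groupoid of germs of $G$. By the third, $\bmF(\cG_Y^Y)=G$. Every bisection is locally of the form $S_vgS_w^{-1}$ with $g\in G$, so $\cG$ is contracting by the fourth property. Now apply Theorem~\ref{C}~(iii).
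\end{proof}

If $G$ is a self-similar group whose elements have finitely many states, then the groupoid of $V_d(G)$ is finite-state. So by Theorem~\ref{C}~(ii), $V_d(G)$ is of type $\F_n$ if and only if this groupoid is.

\subsection{Finite orbits}\label{ss:Houghton}

Let $m\geq1$. Let $\fC$ be the free category on objects $\mfv_0,\dots,\mfv_m$ and morphisms $a_i\colon\mfv_i\to\mfv_i$ and $b_i\colon\mfv_0\to\mfv_i$ for $1\leq i\leq m$. The generators form a finite Garside family, and $\fC^*=\fC^0$. Take $X=\partial\Omega$ and $Y=\bigcup_{i\geq1}X(\mfv_i)$.

Each $X(\mfv_i)$ consists of the isolated points $a_i^kb_i$ with $k\geq0$ and their limit $a_i^\infty$. The isolated points form one orbit with trivial isotropy. Each $a_i^\infty$ is a fixed point, with isotropy generated by the translation $a_i$. So $\bmF((I_l\ltimes X)_Y^Y)$ is the group of those permutations of $m$ copies of $\Nz$ which are eventually translations on each copy. This is Houghton's group $H_m$, which is of type $\F_{m-1}$ but not of type $\F_m$ \cite[\S~5]{Bro}. Hence Theorem~\ref{A} fails for every $n$ if the assumption on orbits is omitted.

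\end{document}
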